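\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{An Optimal Contention Resolution Scheme for Bipartite Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $x$ be a fractional matching in a bipartite graph, and let $R(x)$ contain each edge $e$ independently with probability $x_e$. We show that one can choose a matching inside $R(x)$ that keeps every sampled edge with conditional probability at least $\gamma = 2(1-\lambda)-\lambda^2 \simeq 0.544$, where $\lambda=\ee^{-\lambda}$. By a theorem of Karp and Sipser, no larger constant is possible. This improves the factor $0.509$ of Nuti and Vondr\'ak and proves their conjecture that the correlation gap of bipartite matchings equals $\gamma$. We make no assumption on $\|x\|_\infty$, we allow parallel edges, and we obtain the optimal factor for every scaling $b\in(0,1]$ of the matching polytope. Up to an arbitrarily small loss, the scheme runs in polynomial time. We also show that $\gamma$ cannot be achieved on non-bipartite graphs with parallel edges, even when $\|x\|_\infty\to 0$.
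\end{abstract}

\section{Introduction}

A clinic fills its shifts with volunteers. Each volunteer offers to take each shift independently with some known probability. On average a volunteer makes at most one offer and a shift receives at most one, but on a given day the offers will collide, and the clinic must decline some of them. It would like to announce in advance that every offer, whoever makes it, has a chance of at least $c$ of being accepted. How large can $c$ be? Is the task hardest when all the probabilities are small and equal, or can strong preferences make it harder?

These are questions about \emph{contention resolution schemes} (CRSs). Such a scheme receives a random set that is feasible on average, and discards elements until the set is feasible. It is \emph{$c$-balanced} if each element, given that it appears, is kept with probability at least $c$. The idea goes back to Feige \cite{Feige09}. It was developed into a general rounding method by Chekuri, Vondr\'ak and Zenklusen \cite{CVZ14}, who proved that the optimal factor for matroids is $1-1/\ee$. They also showed that the optimal factor for any constraint equals its \emph{correlation gap}. For matchings, this is the infimum, over fractional matchings $x$ and weights $w\ge0$, of the expected weight of a heaviest matching in the random set, divided by $\sum_e w_ex_e$.

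For bipartite matchings, an upper bound of $\gamma\simeq0.544$ comes from the work of Karp and Sipser \cite{KS81} on sparse random graphs. From below, Guruganesh and Lee \cite{GL17} obtained $0.448$. Bruggmann and Zenklusen \cite{BZ22} obtained $0.476$, and proved that this is optimal among \emph{monotone} schemes, in which the presence of more edges never makes a given edge likelier to be kept. The work closest to ours is that of Nuti and Vondr\'ak \cite{NV23}. They gave a $0.509$-balanced scheme for bipartite graphs, and showed that the Karp--Sipser algorithm is $(\gamma-o(1))$-balanced on simple graphs as $\|x\|_\infty\to0$. They conjectured that $\gamma$ is the right answer for all bipartite instances, and suggested that it might be right for non-bipartite ones too. As far as we know, $0.509$ has remained the best bound, even for unit weights; see \cite{Conn26} for a recent use of it.

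Online schemes have received more attention. For edges arriving in random order, MacRury, Ma and Grammel \cite{MMG25} achieve $0.476$ on bipartite graphs and $0.474$ on general graphs, and show that $1/2$ cannot be exceeded. For the class of stationary online schemes, Aminian, Niazadeh and Nuti \cite{ANN26} recently found the optimal bipartite factor $(3-\sqrt5)/2$, and general graphs are strictly harder in that model \cite{Stat26}. All the schemes in this paper are offline.

\subsection{Our results}

Our graphs $G=(V,E)$ are finite and loopless, and they may have parallel edges. We write $\delta(u)$ for the set of edges at $u$. A vector $x\in[0,1]^E$ has \emph{load at most $b$} if $\sum_{e\in\delta(u)}x_e\le b$ for all $u\in V$. In a bipartite graph, the vectors of load at most $1$ are exactly the fractional matchings. We ignore edges with $x_e=0$.

\paragraph{The problem.} We know $G$ and $x$, and we observe a set $R(x)$ that contains each edge $e$ independently with probability $x_e$. A $c$-balanced scheme is a randomized rule that outputs a matching $M\subseteq R(x)$ with
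\[
\Pr[e\in M\mid e\in R(x)]\ge c\qquad\text{for all } e\in E.
\]

For $b\in(0,1]$, let $\lambda_b$ be the unique real solution of $\lambda=\ee^{-b\lambda}$, and put
\[
\gamma_b=\frac{2(1-\lambda_b)}{b}-\lambda_b^2 .
\]
Thus $\lambda_1=0.56714\ldots$, and $\gamma:=\gamma_1=0.54406\ldots$ is the Karp--Sipser constant. Our main result settles the bipartite problem.

\begin{theorem}\label{thm:main}
Every fractional matching in a bipartite graph has a $\gamma$-balanced contention resolution scheme. More generally, for $b\in(0,1]$, every vector of load at most $b$ in a bipartite graph has a $\gamma_b$-balanced scheme. For each $b$, the constant $\gamma_b$ is the largest possible.
\end{theorem}

In particular, the correlation gap of bipartite matchings is exactly $\gamma$. The clinic can promise $54.4\%$, and strong preferences never force it to promise less. By the upper bounds quoted above, neither a monotone scheme nor a random-order online scheme can make this promise.

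Theorem~\ref{thm:main} is proved by duality, but it has an algorithmic version.

\begin{theorem}\label{thm:alg}
In the setting of Theorem~\ref{thm:main}, for every $\epsilon\in(0,1/2]$, there is a $(\gamma_b-2\epsilon)$-balanced scheme that runs in time polynomial in the input size and $1/\epsilon$.
\end{theorem}

It is natural to ask whether Theorem~\ref{thm:main} holds for all graphs. It does not.

\begin{theorem}\label{thm:K4}
There are non-bipartite graphs with parallel edges, and points $x$ in their matching polytopes with $\|x\|_\infty$ arbitrarily small, that have no $0.5435$-balanced scheme.
\end{theorem}

Nuti and Vondr\'ak observed that their theorem for small $\|x\|_\infty$ would cover all $x$ if it could be extended to graphs with parallel edges. Theorems~\ref{thm:main} and~\ref{thm:K4} show that this extension is true for bipartite graphs and false in general. We do not determine whether $\gamma$ is achievable on \emph{simple} non-bipartite graphs, and we prove no new lower bound for them.

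\subsection{Our techniques}

Rather than design a local rule, we bound the expected weight of a maximum-weight matching for arbitrary weights. As in \cite{BZ22}, we first replace each edge by a Poisson number of copies.

Our starting point is the cavity recursion, which is familiar from the study of matchings in random graphs \cite{Aldous01,GNS06,ZM06,BLS13}. If a vertex $u$ is deleted, each neighbor can make $u$ an \emph{offer}: the weight of their edge, less the neighbor's marginal value in the remaining graph. The marginal value of $u$ is its best offer. On a forest, the optimum is half the sum, over all vertices, of the two best offers; this is a form of the Bethe formula of the cavity method. On a random tree the offers are also independent, and one can solve for their distribution. Neither fact holds for a general fractional matching, whose support may be full of short cycles with large probabilities.

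We do not try to show that the resulting errors are small. Instead, we express them all through a single nonnegative quantity $\Gamma$.
\begin{itemize}
\item An exchange argument shows that the Bethe formula for twice the optimum is too large by at most $\Gamma/2$ (Lemma~\ref{lem:first}).
\item The same $\Gamma$ is exactly the amount by which the offers exceed the value that the tree recursion predicts. So cycles also help. This gain enters with a coefficient close to $\lambda_1$, and it outweighs the loss because $\lambda_1>1/2$.
\item These two facts already give a factor of about $0.537$. The remaining loss comes from fluctuations of the offers. We control it with a second inequality, obtained by deleting both endpoints of an edge, whose error is again a multiple of $\Gamma$ (Lemma~\ref{lem:second}).
\end{itemize}
Weights are handled by integrating over thresholds, and across an edge of weight $w$ we pair the threshold $t$ with $w-t$. This pairing also underlies the unfolded graph of Kao, Lam, Sung and Ting \cite{KLST01}. What is left at the end is an elementary inequality in one variable.

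\subsection{The analogues of van der Waerden's conjecture}

Nuti and Vondr\'ak \cite[Conjectures 1 and 2]{NV23} proposed two stronger statements, modeled on van der Waerden's conjecture for permanents. The first is that, among doubly stochastic $n\times n$ matrices $x$, the uniform matrix minimizes the expected size of a maximum matching in $R(x)\subseteq K_{n,n}$. The second is a weighted version. Our theorem proves both up to a factor of $1+o(1)$.

\begin{corollary}
For every $n$, every doubly stochastic $n\times n$ matrix $x$ and all weights $w\ge0$, the expected weight of a heaviest matching in $R(x)$ is at least $\gamma\sum_{i,j}w_{ij}x_{ij}$. For the uniform matrix with equal weights, it is $(\gamma+o(1))\sum_{i,j}w_{ij}x_{ij}$.
\end{corollary}

The first assertion follows from Theorem~\ref{thm:main}, and the second is the Karp--Sipser formula recalled in Section~\ref{sec:together}. Whether the uniform matrix is the exact minimizer for each $n$ remains open.

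\section{An optimal scheme for bipartite matchings}\label{sec:main}

Fix a bipartite graph $G=(V,E)$, a vector $x$ of load at most $b\in(0,1]$, and weights $w\in\RR_{\ge0}^E$. Throughout this section $\lambda=\lambda_b$. The letter $H$ denotes a graph on $V$ whose edges are copies of edges of $G$, with the same weights, and $\nu(H)$ is the maximum weight of a matching in $H$. Let $P$ be the random graph that contains a $\mathrm{Poisson}(x_e)$ number of copies of each $e\in E$, independently. We will deduce the lower bound in Theorem~\ref{thm:main} from the following stronger statement.

\begin{theorem}\label{thm:poisson}
$\displaystyle \E[\nu(P)]\ge\gamma_b\sum_{e\in E}w_ex_e$.
\end{theorem}

Section~\ref{sec:offers} is deterministic, and it contains the only uses of bipartiteness. Sections~\ref{sec:first} and~\ref{sec:second} prove the two inequalities described above. Sections~\ref{sec:calc} and~\ref{sec:together} combine them.

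\subsection{Marginal values and offers}\label{sec:offers}

We write $H-u$ for $H$ with all edges at the vertex $u$ deleted, and $H-f$ for $H$ with the single edge $f$ deleted. We write $y_+=\max\{y,0\}$. The \emph{marginal value} of $u$ is
\[
m_u(H)=\nu(H)-\nu(H-u)\ge0 .
\]
For an edge $e=uv$ of $G$, or a copy of it, the \emph{offer} of $e$ to $u$ is
\[
o_u(e)=w_e-m_v(H-u).
\]
It depends only on $H-u$. Let $o_u^{(1)}\ge o_u^{(2)}$ be the two largest of the numbers $o_u(f)_+$, where $f$ ranges over the edges of $H$ at $u$, and the list is padded with zeros. The heaviest matching that contains an edge $f=uv$ of $H$ has weight $w_f+\nu(H-u-v)=\nu(H-u)+o_u(f)$. Hence
\begin{equation}\label{eq:rec}
m_u(H)=o_u^{(1)} .
\end{equation}

A bipartite multigraph of maximum degree at most two consists of paths and even cycles, so its edges can be split into two matchings. We use this fact twice. The first use is the classical observation of Shapley \cite{Shapley62} that vertices on opposite sides are complements.

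\begin{lemma}\label{lem:shapley}
If $u$ and $v$ are on opposite sides of $G$, then
\[
m_u(H)-m_u(H-v)=m_v(H)-m_v(H-u)\ge0 .
\]
\end{lemma}

\begin{proof}
Both differences equal $\nu(H)+\nu(H-u-v)-\nu(H-u)-\nu(H-v)$. Take an optimal matching of $H-u$, an optimal matching of $H-v$, and an auxiliary edge $uv$. Their union, with multiplicities, is bipartite of maximum degree at most two. Split it into two matchings and discard the auxiliary edge. What remains is a matching of $H-u-v$ and a matching of $H$, of total weight $\nu(H-u)+\nu(H-v)$.
\end{proof}

For an edge $f=uv$ of $H$, define
\[
g_u(f)=\big(w_f-m_v(H-u)\big)_+-\big(w_f-m_v(H-f)\big)_+ .
\]
Lemma~\ref{lem:shapley}, applied to $H-f$, shows that $g_u(f)\ge0$. If $f$ lies on no cycle, then $g_u(f)=0$. The next lemma charges the error in the Bethe formula to these quantities. The factor $1/2$ is essential for us.

\begin{lemma}\label{lem:bethe}
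For every $H$,
\[
2\nu(H)\ge\sum_{u\in V}\Big(o_u^{(1)}+o_u^{(2)}-\frac12\sum_{f\in H,\ f\ni u}g_u(f)\Big).
\]
\end{lemma}

\begin{proof}
Fix an optimal matching $M$ of $H$. If $u$ is unmatched, then $m_u(H)=0$, and we put $\rho_u=0$. If $u$ is matched by $f=uv$, then $\nu(H)=w_f+\nu(H-u-v)$. This gives $o_u(f)=m_u(H)=o_u^{(1)}$, and we put
\[
\rho_u=w_f-m_v(H)=m_u(H-v)\ge0 .
\]
The two endpoints of each $f\in M$ contribute $2w_f$ to $\sum_u(m_u(H)+\rho_u)$. Therefore $2\nu(H)=\sum_u(o_u^{(1)}+\rho_u)$, and it is enough to prove, for each $u$, that
\begin{equation}\label{eq:local}
\sum_{f\in H,\ f\ni u}g_u(f)\ge2\big(o_u^{(2)}-\rho_u\big).
\end{equation}
This is clear if $o_u^{(2)}=0$. Otherwise $u$ is matched by an edge $f_1=uv_1$ with offer $o_u^{(1)}$, and $H$ has another edge $f_2=uv_2$ with offer $o_u^{(2)}$. Possibly $v_1=v_2$. We show that each of these two edges contributes at least $o_u^{(2)}-\rho_u$.

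\emph{The edge $f_1$.} By \eqref{eq:rec}, deleting $f_1$ lowers $\nu$ by $o_u^{(1)}-o_u^{(2)}$. It does not change $\nu(H-v_1)$, so it lowers $m_{v_1}$ by the same amount. Thus
\[
w_{f_1}-m_{v_1}(H-f_1)=\rho_u+o_u^{(1)}-o_u^{(2)}\ge0,
\]
and $g_u(f_1)=o_u^{(2)}-\rho_u$.

\emph{The edge $f_2$.} Let $M'$ be an optimal matching of $H-v_2$. The union of $M-f_1$, $M'$ and $\{f_2\}$, with multiplicities, has maximum degree at most two, and $v_1$ has degree at most one in it. So it splits into two matchings of $H$, one of which misses $v_1$. Comparing weights,
\[
\nu(H)-w_{f_1}+\nu(H-v_2)+w_{f_2}\le\nu(H)+\nu(H-v_1).
\]
This says that $w_{f_2}-m_{v_2}(H)\le w_{f_1}-m_{v_1}(H)=\rho_u$. Since $f_2\notin M$, we have $m_{v_2}(H-f_2)=m_{v_2}(H)$. As $\rho_u\ge0$, it follows that $g_u(f_2)\ge o_u^{(2)}-\rho_u$.

All other terms on the left of \eqref{eq:local} are nonnegative, so \eqref{eq:local} holds.
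\end{proof}

\subsection{Deleting one vertex}\label{sec:first}

From now on, offers are computed in $H=P$. For a vertex $u$ and a threshold $t\ge0$, let
\[
d_u(t)=\sum_{e\in\delta(u)}x_e\one[w_e>t],\qquad
s_u(t)=\sum_{e\in\delta(u)}x_e\one[o_u(e)>t],\qquad
p_u(t)=\ee^{-s_u(t)} .
\]
Here the sums run over edges of $G$. The number $d_u(t)$ is deterministic, while $s_u(t)$ and $p_u(t)$ are functions of $P-u$. Since $o_u(e)\le w_e$, we always have
\[
0\le s_u(t)\le d_u(t)\le b .
\]
The edges of $P$ at $u$ are independent of $P-u$. So, given $P-u$, the number of them whose offer to $u$ exceeds $t$ is Poisson with mean $s_u(t)$. With \eqref{eq:rec}, this gives
\begin{equation}\label{eq:law}
\Pr[m_u(P)\le t\mid P-u]=p_u(t),\qquad
\Pr[o_u^{(2)}\le t\mid P-u]=(1+s_u(t))\,p_u(t).
\end{equation}

For an expression $F$ in the variables $d,s,p$, we use the shorthand
\[
\av{F}=\sum_{u\in V}\int_0^\infty\E\big[F(d_u(t),s_u(t),p_u(t))\big]\,dt .
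\]
Every integrand that we use is bounded and vanishes for $t\ge\max_ew_e$. For example, $\av{d}=2\sum_ew_ex_e$. Finally, define
\begin{equation}\label{eq:Gamma}
\Gamma=\sum_{u\in V}\ \sum_{e=uv\in\delta(u)}x_e\,
\E\Big[\big(w_e-m_v(P-u)\big)_+-\big(w_e-m_v(P)\big)_+\Big].
\end{equation}

\begin{lemma}\label{lem:first}
We have $\Gamma=\av{s-dp}\ge0$ and
\[
2\,\E[\nu(P)]\ge\av{2-2p-sp}-\tfrac12\Gamma .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:shapley} gives $\Gamma\ge0$. The first terms in \eqref{eq:Gamma} add up to $\av{s}$, because $o_u(e)_+=\int_0^\infty\one[o_u(e)>t]\,dt$. For the second terms, \eqref{eq:law} gives
\[
\E\big[(w_e-m_v(P))_+\big]=\int_0^{w_e}\E[p_v(t)]\,dt .
\]
Grouping these terms by $v$, we see that they add up to $\av{dp}$.

Now take expectations in Lemma~\ref{lem:bethe}. By \eqref{eq:law}, $\sum_u\E[o_u^{(1)}+o_u^{(2)}]=\av{2-2p-sp}$. A Poisson variable $N$ of mean $x_e$ satisfies $\E[N\phi(N-1)]=x_e\E[\phi(N)]$. Hence, for any bounded function $F$ of a graph, we have the Mecke formula
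\[
\E\Big[\sum_{f\in P,\ f\text{ a copy of }e}F(P-f)\Big]=x_e\,\E[F(P)] .
\]
Apply it with $F(H)=(w_e-m_v(H-u))_+-(w_e-m_v(H))_+$, for which $F(P-f)=g_u(f)$. Summing over $u$ and $e\in\delta(u)$ gives $\E\big[\sum_u\sum_{f\ni u}g_u(f)\big]=\Gamma$.
\end{proof}

\subsection{Deleting both ends of an edge}\label{sec:second}

For unit weights on a $\mathrm{Poisson}(b)$ Galton--Watson tree, one has $s=b\lambda$, $p=\lambda$ and $\Gamma=0$. The next lemma limits how far a general instance can stray from this. It uses the concave function
\[
\psi(p)=2\lambda^2-(p-2\lambda)^2 ,
\]
which is chosen so that the inequality is tight on the tree.

\begin{lemma}\label{lem:second}
$\av{sp}\ge\av{d\,\psi(p)}+(2\lambda-1)\,\Gamma$.
\end{lemma}

\begin{proof}
We split each term into contributions of single edges. For an edge $e=uv$ of $G$, write $w=w_e$ and
\[
A=m_u(P-v),\qquad B=m_v(P-u),\qquad I=m_u(P)-A=m_v(P)-B .
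\]
By Lemma~\ref{lem:shapley}, $I$ is well defined and nonnegative. The offer $o_u(e)=w-B$ is a function of $P-u$, so \eqref{eq:law} gives
\[
\int_0^\infty\E\big[\one[o_u(e)>t]\,p_u(t)\big]\,dt
=\int_0^\infty\Pr[A+I\le t<w-B]\,dt=\E\big[(w-A-B-I)_+\big].
\]
The same holds with $v$ in place of $u$. Therefore
\begin{equation}\label{eq:sp}
\av{sp}=\sum_{e\in E}x_e\cdot2\,\E\big[(w-A-B-I)_+\big],
\end{equation}
where $w,A,B,I$ depend on $e$.

Fix $e$ and condition on $K=P-u-v$. The variable $A$ now depends only on the edges at $u$ that do not go to $v$, and $B$ only on the edges at $v$ that do not go to $u$. So $A$ and $B$ are conditionally independent. For $t\in[0,w]$, define
\begin{align*}
\alpha(t)&=\Pr[A\le t\mid K], & y(t)&=\Pr[A\le t<A+I\mid K],\\
\beta(t)&=\Pr[B\le w-t\mid K], & z(t)&=\Pr[B\le w-t<B+I\mid K].
\end{align*}
Independence gives
\begin{equation}\label{eq:indep}
\E\big[(w-A-B)_+\mid K\big]=\int_0^w\alpha\beta\,dt .
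\end{equation}

Next we bound the effect of $I$. We have
\[
(w-A-B-I)_+=(w-A-B)_+-L,\qquad\text{where } L=\min\{I,(w-A-B)_+\}.
\]
Put $h=\alpha-\beta$. This function is determined by $K$, is nondecreasing, and satisfies $|h|\le1$. If $L>0$, then the intervals
\[
J=[A,\ A+L),\qquad J'=(w-B-L,\ w-B]
\]
lie in $[0,w]$ and have length $L$. Up to endpoints, $J'$ is $J$ shifted to the right by $w-A-B-L\ge0$. Hence $\int_Jh\le\int_{J'}h$, that is,
\[
2L\le\int_J(1-h)\,dt+\int_{J'}(1+h)\,dt .
\]
Every $t\in J$ satisfies $A\le t<A+I$, and every $t\in J'$ satisfies $B\le w-t<B+I$. Since $1\pm h\ge0$, taking conditional expectations gives
\[
2\,\E[L\mid K]\le\int_0^w\big((1-h)y+(1+h)z\big)\,dt .
\]
Together with \eqref{eq:indep}, this yields
\begin{equation}\label{eq:edge}
2\,\E\big[(w-A-B-I)_+\mid K\big]\ge\int_0^w\big(2\alpha\beta-(1-h)y-(1+h)z\big)\,dt .
\end{equation}

Let $D=\alpha+\beta-2\lambda$. Expanding both sides verifies the identity
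\begin{align*}
2\alpha\beta-(1-h)y-(1+h)z
={}&\psi(\alpha-y)+\psi(\beta-z)+(2\lambda-1)(y+z)\\
&+D^2-D(y+z)+y^2+z^2 .
\end{align*}
Its second line equals $(D-\frac{y+z}{2})^2+y^2+z^2-\frac{(y+z)^2}{4}$, which is nonnegative.

It remains to identify the terms in the first line. Since $K$ is a function both of $P-u$ and of $P-v$, \eqref{eq:law} shows that
\[
\alpha(t)-y(t)=\E[p_u(t)\mid K],\qquad \beta(t)-z(t)=\E[p_v(w-t)\mid K].
\]
By the concavity of $\psi$, we get $\E[\psi(\alpha(t)-y(t))]\ge\E[\psi(p_u(t))]$, and likewise for $v$. So averaging \eqref{eq:edge} over $K$ gives
\[
2\,\E\big[(w-A-B-I)_+\big]\ge\int_0^w\E\big[\psi(p_u(t))+\psi(p_v(t))\big]\,dt+(2\lambda-1)\int_0^w\E[y+z]\,dt .
\]
Multiply by $x_e$ and sum over $e\in E$. The left side becomes $\av{sp}$ by \eqref{eq:sp}, and the first integral becomes $\av{d\,\psi(p)}$. Finally,
\[
\int_0^w\E[y+z]\,dt=\E\big[(w-A)_+-(w-A-I)_++(w-B)_+-(w-B-I)_+\big],
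\]
so the last integral becomes $\Gamma$ by \eqref{eq:Gamma}.
\end{proof}

\subsection{An inequality in one variable}\label{sec:calc}

We have $0.567<\lambda_1<0.568$. Since $b\le1$, we also have $\lambda_1\le\lambda<1$. It follows that
\begin{equation}\label{eq:num}
\lambda>0.567,\qquad b(1-\lambda)<0.433,\qquad b\lambda=-\ln\lambda\le-\ln\lambda_1=\lambda_1<0.568 .
\end{equation}
Set $a=0.15$ and $\theta=(1-a)\lambda$. With $p=\ee^{-s}$, define
\[
\Phi(s)=2-2p-(1+a)sp-\theta s,\qquad \Psi(s)=\theta p+a\,\psi(p).
\]

\begin{lemma}\label{lem:calc}
If $0\le s\le d\le b$, then $\Phi(s)+d\,\Psi(s)\ge\gamma_b\,d$.
\end{lemma}

\begin{proof}
The inequality is affine in $d$. So it suffices to prove, for all $s\in[0,b]$, that it holds with $d=0$ and with $d=b$.

\emph{The case $d=0$.} We have $\Phi(0)=0$ and
\[
\Phi'(s)=p\big(1-a+(1+a)s\big)-\theta\ge(1-a)\big((1+s)\ee^{-s}-\lambda\big).
\]
The function $(1+s)\ee^{-s}$ is decreasing, and $\ee^b\le1+b+b^2\le(1+b)(1+b/2)$. Therefore
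\[
(1+s)\ee^{-s}\ge(1+b)\ee^{-b}\ge\frac1{1+b/2}\ge\ee^{-b/2}\ge\ee^{-b\lambda}=\lambda .
\]
Hence $\Phi\ge0$ on $[0,b]$.

\emph{The case $d=b$.} Put $\eta=s-b\lambda$ and $r=1-\ee^{-\eta}$. Then $p=\lambda(1-r)$ and $\psi(p)=\lambda^2(1-2r-r^2)$. Using $b\gamma_b=2-2\lambda-b\lambda^2$, we find
\begin{equation}\label{eq:twoterms}
\frac{\Phi(s)+b\,\Psi(s)-b\gamma_b}{\lambda}=\big[2r-(2-r)\eta\big]+a\,r\,(\eta-b\lambda r).
\end{equation}

Suppose first that $\eta\le0$, so that $r\le0$. The bracket equals $2-\eta-(2+\eta)\ee^{-\eta}$. It vanishes at $\eta=0$ and has derivative $(1+\eta)\ee^{-\eta}-1\le0$, so it is nonnegative. Also $\eta-b\lambda r=s+b\ee^{-s}-2b\lambda$ is nondecreasing in $s\ge0$ and vanishes at $s=b\lambda$, so it is nonpositive. Thus both terms in \eqref{eq:twoterms} are nonnegative.

Suppose now that $\eta>0$. By \eqref{eq:num}, $\eta<0.433$, and so $0<r<1-\ee^{-0.433}<0.352$. From the series $\eta=\sum_{k\ge1}r^k/k$ we get
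\[
(2-r)\eta-2r=\sum_{k\ge3}\frac{k-2}{k(k-1)}\,r^k\le\frac{r^3}{6(1-r)}\le0.258\,r^3 .
\]
Here each coefficient is at most $1/6$ because $(k-3)(k-4)\ge0$. The same series and \eqref{eq:num} give
\[
a\,r\,(\eta-b\lambda r)\ge0.15\,r^2\,(0.432+r/2)=0.0648\,r^2+0.075\,r^3 .
\]
So \eqref{eq:twoterms} is at least $r^2(0.0648-0.183\,r)$. This is positive, since $0.183\cdot0.352<0.0645$.
\end{proof}

\subsection{Putting the pieces together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
By Lemma~\ref{lem:second}, the quantity $\av{sp}-\av{d\,\psi(p)}-(2\lambda-1)\Gamma$ is nonnegative. Subtracting $a$ times it from the bound of Lemma~\ref{lem:first}, we obtain
\[
2\,\E[\nu(P)]\ge\av{2-2p-(1+a)sp+a\,d\,\psi(p)}-\Big(\frac12-a(2\lambda-1)\Big)\Gamma .
\]
The coefficient $\frac12-a(2\lambda-1)$ is at most $\theta$, because
\[
\theta-\frac12+a(2\lambda-1)=1.15\,\lambda-0.65>0
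\]
by \eqref{eq:num}. Since $\Gamma=\av{s-dp}\ge0$, Lemma~\ref{lem:calc} now gives
\begin{align*}
2\,\E[\nu(P)]&\ge\av{2-2p-(1+a)sp+a\,d\,\psi(p)-\theta(s-dp)}\\
&=\av{\Phi(s)+d\,\Psi(s)}\ \ge\ \gamma_b\av{d}\ =\ 2\gamma_b\sum_ew_ex_e .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The graph $P$ contains a copy of $e$ with probability $1-\ee^{-x_e}\le x_e$, independently over $e$. Further copies do not change $\nu$. So we can couple $P$ with $R(x)$ in such a way that $\nu(R(x))\ge\nu(P)$, and Theorem~\ref{thm:poisson} gives
\begin{equation}\label{eq:gap}
\E[\nu(R(x))]\ge\gamma_b\sum_ew_ex_e\qquad\text{for all }w\in\RR_{\ge0}^E .
\end{equation}

We convert this into a scheme by the duality argument of \cite{CVZ14}. Let $Y$ be the set of vectors $(\Pr[e\in M])_{e\in E}$ over all randomized rules that select a matching $M\subseteq R(x)$. It is a polytope, since there are finitely many deterministic rules. If no point of $Y$ dominated $\gamma_bx$, then a hyperplane would strictly separate $Y$ from $\gamma_bx+\RR_{\ge0}^E$. Its normal would be a vector $w\ge0$ with
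\[
\max_{y\in Y}\sum_e w_ey_e<\gamma_b\sum_e w_ex_e .
\]
The left side equals $\E[\nu(R(x))]$, which contradicts \eqref{eq:gap}. So a $\gamma_b$-balanced scheme exists.

The matching upper bound is known. For $b\le1$, a maximum matching of the Erd\H{o}s--R\'enyi graph $G(n,b/n)$ has expected size $(1-\lambda_b-\frac12b\lambda_b^2+o(1))\,n$ \cite{KS81}. The limiting size per vertex depends only on the local weak limit of the graph \cite{BLS13}, which is the $\mathrm{Poisson}(b)$ Galton--Watson tree. For $G=K_{n,n}$ and $x_e=b/n$, the graph $R(x)$ has the same local limit and has $2n$ vertices. Its maximum matching therefore has expected size $(b\gamma_b+o(1))\,n$. A $c$-balanced scheme would output $cbn$ edges or more in expectation, so $c\le\gamma_b+o(1)$.
\end{proof}

\subsection{A polynomial-time scheme}

Inequality \eqref{eq:gap} can be turned into an algorithm by the standard multiplicative weights method \cite{AHK12}. For $S\subseteq E$, let $M_w(S)$ be a maximum-weight matching in $S$, found by some fixed deterministic polynomial-time algorithm. Let $T=\lceil\epsilon^{-2}\ln(|E|+1)\rceil$.

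\paragraph{The scheme:}
\begin{enumerate}
\item Start with $\kappa_e=1$ for every edge $e$. For $j=1,\dots,T$, do the following.
\begin{enumerate}
\item Set $\mu^j_e=\kappa_e/\sum_{e'}\kappa_{e'}$ and $w^j_e=\mu^j_e/x_e$.
\item Draw a fresh sample $R^j$ distributed as $R(x)$, and set $\xi^j_e=\one[e\in M_{w^j}(R^j\cup\{e\})]$.
\item Multiply each $\kappa_e$ by $1-\epsilon\xi^j_e$.
\end{enumerate}
\item Given the actual set $R(x)$, choose $j\in\{1,\dots,T\}$ uniformly at random and output $M_{w^j}(R(x))$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The running time is clearly polynomial. Let $c_e(w)=\Pr[e\in M_w(R(x))\mid e\in R(x)]$. Given the first $j-1$ rounds, $\xi^j_e$ has expectation $c_e(w^j)$. By \eqref{eq:gap},
\[
\sum_e\mu^j_e\,c_e(w^j)=\sum_ew^j_e\,x_e\,c_e(w^j)\ge\gamma_b\sum_ew^j_ex_e=\gamma_b .
\]
Thus $\E[\mu^j\cdot\xi^j]\ge\gamma_b$ for every $j$.

Round $j$ multiplies $\sum_e\kappa_e$ by $1-\epsilon\,\mu^j\cdot\xi^j$. Comparing one final value $\kappa_e$ with the final sum, we get
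\[
(1-\epsilon)^{\sum_j\xi^j_e}\le|E|\exp\Big(-\epsilon\sum_j\mu^j\cdot\xi^j\Big).
\]
Since $-\ln(1-\epsilon)\le\epsilon+\epsilon^2$, it follows that
\[
\sum_j\mu^j\cdot\xi^j\le(1+\epsilon)\sum_j\xi^j_e+\frac{\ln|E|}{\epsilon}\le\sum_j\xi^j_e+2\epsilon T .
\]
Taking expectations gives $\frac1T\sum_j\E[c_e(w^j)]\ge\gamma_b-2\epsilon$. The left side is the probability that the scheme keeps $e$, given that $e\in R(x)$.
\end{proof}

\section{Non-bipartite matchings}

Lemma~\ref{lem:shapley} fails in non-bipartite graphs: the two ends of a path with two edges compete for its middle vertex, and they may also be adjacent. The following example shows that this is a real obstacle, and that the odd-set constraints of the matching polytope do not remove it.

\begin{proof}[Proof of Theorem~\ref{thm:K4}]
Take four vertices, join each pair by $k$ parallel edges, and let $x_e=1/(3k)$ for every edge. The edges can be partitioned into $3k$ perfect matchings, and $x$ is their average. So $x$ lies in the matching polytope, and $\sum_ex_e=2$.

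The six pairs of vertices are adjacent in $R(x)$ independently, each with probability $q_k=1-(1-\frac1{3k})^k$. The graph $R(x)$ contains an edge with probability $1-(1-q_k)^6$. It contains two disjoint edges with probability $1-(1-q_k^2)^3$, because the three perfect matchings of $K_4$ are disjoint. The expected size of a maximum matching is the sum of these two probabilities. As $k\to\infty$, it tends to
\[
2-\ee^{-2}-\big(1-(1-\ee^{-1/3})^2\big)^3=1.08687\ldots<2\cdot0.5435 .
\]
A $c$-balanced scheme outputs at least $2c$ edges in expectation. Hence $c<0.5435$ for all large $k$.
\end{proof}

So when parallel edges are allowed, general matchings are strictly harder than bipartite ones. Any proof of the factor $\gamma$ for simple non-bipartite graphs must use simplicity. In particular, it cannot discard the difference between $R(x)$ and $P$ as we did.

\section{An application to a combinatorial allocation problem}

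Nuti and Vondr\'ak \cite[Section 4]{NV23} apply their scheme to the following problem, which models the assignment of customers to events and time slots.

\paragraph{Allocation with row/column disjointness constraints.} We are given a finite set $X$ of items and a valuation $v_{ij}:2^X\to\RR_{\ge0}$ for each cell $(i,j)$ of an $m\times n$ array. We must give each cell a set $S_{ij}\subseteq X$ so that no item appears twice in a row or twice in a column. The objective is to maximize $\sum_{i,j}v_{ij}(S_{ij})$.

\medskip
A valuation $v$ is \emph{fractionally subadditive} if $\sum_k\alpha_kv(T_k)\ge v(S)$ whenever $\alpha_k\ge0$ and $\sum_k\alpha_k\one_{T_k}\ge\one_S$. A \emph{demand oracle} takes prices for the items and returns a set that maximizes value minus total price. For such valuations, \cite{NV23} gives a $0.509$-approximation. Their rounding procedure yields a better factor when it is run with our scheme.

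\begin{corollary}
For every fixed $\epsilon>0$, this problem has a randomized polynomial-time $(\gamma-\epsilon)$-approximation for fractionally subadditive valuations given by demand oracles.
\end{corollary}

\begin{proof}
The configuration LP asks for a distribution over subsets of $X$ for each cell. Each item must occur at most once in expectation in each row and in each column, and the total expected value is maximized. This LP is a relaxation of the problem, and it can be solved in polynomial time with demand oracles \cite[Section 4]{NV23}.

Draw a set $R_{ij}$ from the distribution of each cell, independently. For a fixed item, the cells whose sets contain it are distributed as $R(x)$ for a fractional matching $x$ of $K_{m,n}$. Apply a $(\gamma-\epsilon)$-balanced scheme from Theorem~\ref{thm:alg} to these cells, and leave the item only in the selected ones. Doing this for all items produces a feasible allocation $S_{ij}\subseteq R_{ij}$.

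The other cells are independent of $R_{ij}$. So, given $R_{ij}=S$, each item of $S$ remains in $S_{ij}$ with probability at least $\gamma-\epsilon$. The conditional distribution of $S_{ij}$, divided by $\gamma-\epsilon$, is then a fractional cover of $S$. Hence $\E[v_{ij}(S_{ij})]\ge(\gamma-\epsilon)\,\E[v_{ij}(R_{ij})]$, and summing over the cells completes the proof.
\end{proof}

\end{document}
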